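# The affine Stein–Tomas theorem for all convex and all algebraic surfaces in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the endpoint $L^{4/3}\to L^2$ Fourier restriction inequality with affine surface measure for every convex surface in $\mathbb R^3$, with an absolute constant and no smoothness assumption. We also prove it for every algebraic surface, with a constant depending only on the degree, and for every compact real-analytic surface.

## 1. Introduction

Let $S\subset\mathbb R^3$ be a surface with area measure $\sigma$ and Gaussian curvature $\kappa$. Its *affine surface measure* is $d\mu=|\kappa|^{1/4}d\sigma$. On the graph of a function $\phi$ this is $|\det D^2\phi(\xi)|^{1/4}d\xi$. The affine Stein–Tomas problem asks for which surfaces, and how uniformly,

$$
\|\widehat F\|_{L^2(\mu)}\le C\|F\|_{L^{4/3}(\mathbb R^3)}. \tag{1}
$$

### Previous results

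For compact smooth surfaces with $\kappa\neq0$, (1) is the Stein–Tomas theorem. In the plane, Sjölin [Sj] proved affine restriction estimates for all convex $C^2$ curves, with constants independent of the curve. Carbery and Ziesler [CZ] took up the question of such a universal theorem in higher dimensions. Their oscillating examples show that some global hypothesis is needed. Moreover, the decay estimate behind the usual proof of (1) can fail even for convex surfaces of finite type [CDMM].

Inequality (1) was known for the following degenerate surfaces:

- graphs of polynomials $p_1(\xi_1)+p_2(\xi_2)$ and of certain elliptic polynomials (Kenig, Ponce and Vega [KPV]);
- convex surfaces of revolution, under conditions on the profile [O2, AS, CKZ1, Sh, St];
- graphs of homogeneous polynomials (Carbery, Kenig and Ziesler [CKZ2]);
- graphs of mixed homogeneous functions whose Hessian determinant is nowhere flat (Palle [P]).

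In the last two cases the constant depends on the surface. The problem of obtaining a constant that depends only on the degree is posed in [CKZ2].

The best general results fall short of (1). Oberlin [O3] proved the weak-type bound $L^{4/3}\to L^{2,\infty}(\mu)$ under multiplicity hypotheses, which hold uniformly for polynomials of bounded degree. Li [Li] used decoupling to treat all compact smooth surfaces, either with the weight $|\kappa|^{1/4+\varepsilon}$ or with a loss $R^\varepsilon$ on balls of radius $R$. He left open whether the loss is necessary for convex surfaces of finite type, or for polynomial surfaces. The recent scale-invariant estimates of Craig and Stovall [CS] assume nonvanishing curvature.

### New results

**Theorem 1.** *Let $S\subset\mathbb R^3$ be one of the following:*

*(a) the boundary of a closed convex set with nonempty interior, where $\kappa$ is the almost everywhere defined Aleksandrov curvature;*

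*(b) the set $\{P=0,\ \nabla P\ne0\}$, where $P$ is a real polynomial of degree at most $D$;*

*(c) a $C^2$ surface definable in an o-minimal expansion of the real field.*

*Then*

$$
\|\widehat{f\mu}\|_{L^4(\mathbb R^3)}\le C\|f\|_{L^{2,4}(\mu)}. \tag{2}
$$

*In particular (1) holds. The constant is absolute in case (a), depends only on $D$ in case (b), and depends on $S$ in case (c).*

Here $L^{2,4}\supset L^2$ is the Lorentz space, so (1) follows from (2) by duality. Case (c) covers compact pieces of real-analytic surfaces, since they are covered by finitely many graphs definable in $\mathbb R_{\rm an}$. Theorem 1 answers the question of Carbery, Kenig and Ziesler and both of Li's questions.

**Corollary 2.** *Let $\phi:\mathbb R^2\to\mathbb R$ be convex, or a polynomial of degree at most $D$. For $0\le s\le 1/4$,*

$$
\Big\|\int e^{i(x\cdot\xi+t\phi(\xi))}|\det D^2\phi(\xi)|^{s/2}g(\xi)\,d\xi\Big\|_{L_t^{1/s}L_x^{2/(1-2s)}}\le C\|g\|_2 .
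$$

*The constant is absolute in the first case and depends only on $D$ in the second.*

Indeed, $s=1/4$ follows from Theorem 1, $s=0$ is Plancherel's theorem, and Stein's interpolation theorem gives the rest.

Our method is tied to the exponent $4$ and does not reach the Stein–Tomas exponent in higher dimensions. Its last step does upgrade Oberlin's weak-type theorem to strong type in every dimension.

**Theorem 3.** *Let $d\ge3$, let $\phi$ be a real polynomial of degree at most $D$ on $\mathbb R^{d-1}$, and let $\mu$ be the measure $|\det D^2\phi|^{1/(d+1)}d\xi$ on its graph. Then*

$$
\|\widehat F\|_{L^{4(d-1)/(d+1)}(\mu)}\le C_{d,D}\|F\|_{L^{4/3}(\mathbb R^d)}.
$$

### Method

The scheme resembles that of Palle [P]. There the surface is cut into pieces that are rescaled affinely, and the Hessian weight exactly absorbs each rescaling. The pieces have critical size, so they cannot simply be summed. The endpoint is reached because only $O(1)$ of them contribute at that size at any given frequency.

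Palle's pieces come from normal forms, which a general surface does not have. Our pieces are the sets on which the affine conormal lies in a given ellipsoid. Section 3 shows that if many differences of points of $S$ lie in a small set $E$, then many of them come from one piece. Section 4 shows that only few pieces can contribute to a given $E$. Together these give an estimate for autocorrelations beyond $L^2$ (Section 5), which implies (2) (Section 6).

The use of autocorrelations and the change of variables in Lemma 5 are due to Oberlin [O1, O3]. He assumes that three translates of the surface generically meet in boundedly many points. Convex surfaces satisfy no such bound. For example, let $\chi$ be a bump function equal to $1$ near $0$ and supported in $|\xi|<1/2$. For large $M$ the graph of $|\xi|^2+M^{-3}\chi(\xi-2e_1)\sin(M\xi_2)$ is convex, and three of its translates meet transversally in $\gtrsim M$ points. We use the weaker property (B) below instead.

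Lemma 7 is a standard device of extremal graph theory, in the spirit of Erdős and Simonovits [ES]. The study of near-extremal sets as a route to strong-type bounds follows Christ [Ch].

## 2. Two geometric properties

Discard from $S$ the set $\{\kappa=0\}$ and, in case (a), a $\sigma$-null set. Then $S$ is a countable disjoint union of Borel subsets of $C^1$ surfaces. It has a Borel unit normal $n$, which we take to be the outer normal in case (a). The map $n$ has Jacobian $|\kappa|\neq0$, and $S$ is a countable union of sets on which $n$ is Lipschitz. In case (a) these facts follow from Aleksandrov's theorem on twice differentiability and from $C^1$ approximation of Lipschitz graphs [Sch, Fe]. Thus the area formula [Fe, §3.2] applies below.

The *affine conormal* is $\nu=|\kappa|^{-1/4}n$, so that $d\mu=d\sigma/|\nu|$. For $T\in SL_3(\mathbb R)$ and $r>0$ put

$$
S_T(r)=\{x\in S:|T\nu(x)|\le r\},\qquad
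\Delta_T(x_1,x_2,x_3)=\frac{|\det(\nu(x_1),\nu(x_2),\nu(x_3))|}{|T\nu(x_1)|\,|T\nu(x_2)|\,|T\nu(x_3)|}\le1 .
$$

**Lemma 4.** *There is $N\ge1$, with the same dependence as the constant in Theorem 1, such that the following hold for all $T\in SL_3(\mathbb R)$.*

**(A)** *For all $r>0$, $\ \mu(S_T(r))\le Nr^3$.*

**(B)** *For all $y_1,y_2,y_3\in\mathbb R^3$ and all signs $\epsilon_1,\epsilon_2,\epsilon_3$, we have $\sum\Delta_T(x_1,x_2,x_3)\le N$. The sum is over all triples in $S^3$ with $y_1+\epsilon_1x_1=y_2+\epsilon_2x_2=y_3+\epsilon_3x_3$.*

*Proof.* (A) The map $n$ is at most $m$-to-one on $S$ for some finite $m$:

- In case (a), $m=1$. Two points with the same outer normal span a segment in the boundary, which forces $\kappa=0$ at those points.
- In case (b), let $w,w'$ span a plane. The points of $S$ with this tangent plane are nondegenerate solutions of $P=\partial_wP=\partial_{w'}P=0$. So $m\le D^3$ by Bézout's theorem.
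- In case (c), the points with a given tangent direction form a discrete set in a definable family. Uniform finiteness [vdD] applies.

On $S_T(r)$ we have $|\kappa|^{-1/4}\le r/|Tn|$. The area formula gives

$$
\mu(S_T(r))\le r^3\int_S|Tn|^{-3}|\kappa|\,d\sigma\le mr^3\int_{\mathbb S^2}|T\omega|^{-3}d\omega=4\pi mr^3 .
$$

(B) A triple in the sum is determined by the point $z=y_i+\epsilon_ix_i$. If $\Delta_T\ne0$, the three surfaces $y_i+\epsilon_iS$ meet transversally at $z$. In cases (b) and (c) the number of such points is bounded, again by Bézout's theorem or uniform finiteness.

In case (a) let $K$ be the convex set and put $K'=\bigcap_i(y_i+\epsilon_iK)$. At a transversal point $z$, let $C_z$ be the open cone spanned by the three outer normals $n_i=\epsilon_in(x_i)$. For $\zeta\in C_z$, the function $z'\mapsto\zeta\cdot z'$ attains its maximum over $K'$ only at $z$. Hence the cones $C_z$ are disjoint, and so are the cones $TC_z$.

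The cone $TC_z$ contains the open simplex with vertices $0$ and $Tn_i/|Tn_i|$, $i=1,2,3$. This simplex lies in the unit ball and has volume $\Delta_T/6$. Therefore $\sum\Delta_T\le8\pi$. ∎

The rest of the proof of Theorem 1 uses only (A) and (B). Implicit constants may depend on $N$. We write $\mu^2,\mu^3$ for product measures and $|E|$ for Lebesgue measure. All sets are Borel.

For a unit vector $\omega$, the slab $\{|p|\le L,\ |\omega\cdot p|\le\tau\}$ lies in a centred ellipsoid with semi-axes $\sqrt2L,\sqrt2L,\sqrt2\tau$. So (A) gives

$$
\mu\{x\in S_T(L):|\omega\cdot T\nu(x)|\le\tau\}\le3NL^2\tau. \tag{3}
$$

In particular, $\nu$ lies in a given plane through the origin only on a $\mu$-null set.

It follows that $(a,b)\mapsto a-b$ is a submersion at $\mu^2$-almost every pair. Hence, for $\mathcal G\subset S\times S$ of finite measure, the image of $\mu^2|_{\mathcal G}$ under this map has a density $G_{\mathcal G}\in L^1(\mathbb R^3)$. If $\mu_X$ denotes the restriction of $\mu$ to $X$ and $\tilde\mu_X$ its reflection in the origin, then $G_{X\times Y}=\mu_X*\tilde\mu_Y$.

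Define

$$
J_T(x_1,x_2,x_3)=\frac{\det(\nu(x_1),\nu(x_2),\nu(x_3))^2}{\prod_i|T\nu(x_i)|}=\Delta_T^2\prod_i|T\nu(x_i)| .
$$

**Lemma 5.** *For every $h\ge0$ on $\mathbb R^6$ and all signs $\epsilon_i$,*

$$
\int_{S^3}h(\epsilon_1x_1-\epsilon_2x_2,\ \epsilon_1x_1-\epsilon_3x_3)\,J_T\,d\mu^3\le N\int_{\mathbb R^6} h. \tag{4}
$$

*If $X,Y,X',Y'\subset S$ have finite measure and $J_T\ge J>0$ on $X\times Y\times X'$, then*

$$
\int_{\mathbb R^3}G_{X\times Y}^2\,G_{X'\times Y'}\le NJ^{-1}\mu(X)\mu(Y)\mu(Y'). \tag{5}
$$

*Proof.* Write $n_i=n(x_i)$. Up to signs, the derivative of the map inside $h$ is $(t_1,t_2,t_3)\mapsto(t_1-t_2,t_1-t_3)$ on $n_1^\perp\times n_2^\perp\times n_3^\perp$. Its Jacobian equals that of $t_1\mapsto(t_1\cdot n_2,t_1\cdot n_3)$ on $n_1^\perp$, which is $|\det(n_1,n_2,n_3)|$. Since

$$
J_T\,d\mu^3=\Delta_T\,|\det(n_1,n_2,n_3)|\,d\sigma^3,
$$

the area formula and (B) give (4).

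Let $h_1,h_2,h_3\ge0$ be integrable on $\mathbb R^3$. Apply (4) with signs $(+,-,+)$ to $h(y,y')=\int h_1(z)h_2(z+y)h_3(z+y')\,dz$. This gives

$$
\int(\mu_X*h_1)(\tilde\mu_Y*h_2)(\mu_{X'}*h_3)\le NJ^{-1}\prod_i\|h_i\|_1 .
$$

Take $h_1=\tilde\mu_Y*\psi_k$, $h_2=\mu_X*\psi_k$ and $h_3=\tilde\mu_{Y'}*\psi_k$, where $\psi_k\geq 0$ is a standard approximate identity. Fatou's lemma gives (5). ∎

## 3. Finding a piece

A *graph* on a set $V\subset S$ of finite measure is a symmetric set $\mathcal G\subset V\times V$. The degree of $a$ is $\deg_{\mathcal G}(a)=\mu\{b:(a,b)\in\mathcal G\}$. We say that $\mathcal G$ *has differences in $E$* if $a-b\in E$ for all $(a,b)\in\mathcal G$.

In this section $0<\eta\le1/2$ is fixed, and constants may also depend on $\eta$.

**Proposition 6.** *Let $\mathcal G$ be a graph on $V$ with differences in $E$, where $|E|<\infty$. Suppose that, for some $t,v>0$,*

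$$
\mu(V)\le v,\qquad \mu^2(\mathcal G)\ge t^{1-\eta}v^{1+\eta}.
$$

*Then $|E|\gtrsim t^2$. Moreover, there are $T\in SL_3(\mathbb R)$ and $r\lesssim|E|^2t^{-11/3}$ such that*

$$
\mu^2\big(\mathcal G\cap S_T(r)^2\big)\gtrsim t^2 .
$$

We need two elementary lemmas.

**Lemma 7.** *Suppose $\mu^2(\mathcal G)\ge\beta\mu(V)^{1+\eta}>0$. Then there are a set $U\subset V$ of measure $u>0$ and a number $\alpha\ge\beta u^\eta$ such that $\mathcal H=\mathcal G\cap U^2$ satisfies*

$$
\deg_{\mathcal H}(a)\ge\frac\alpha4\quad(a\in U),\qquad
\mu^2(\mathcal H\cap W^2)\le u\alpha\Big(\frac{\mu(W)}u\Big)^{1+\eta}\quad(W\subset U). \tag{6}
$$

*In particular $u\ge\alpha/4$ and $u\alpha/4\le\mu^2(\mathcal H)\le u\alpha$.*

*Proof.* Let $B$ be the supremum of $\mu^2(\mathcal G\cap W^2)/\mu(W)^{1+\eta}$ over sets $W\subset V$ of positive measure. Then $\beta\le B\le\mu(V)^{1-\eta}$. Choose $U_0$ for which the ratio is at least $3B/4$, and put $\alpha_0=B\mu(U_0)^\eta$.

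Obtain $U_{k+1}$ from $U_k$ by deleting the points whose degree in $\mathcal G\cap U_k^2$ is less than $\alpha_0/4$. Let $U=\bigcap_kU_k$. The deleted pairs have total measure at most $\alpha_0\mu(U_0)/2$, whereas $\mu^2(\mathcal G\cap U_0^2)\ge3\alpha_0\mu(U_0)/4$. So $u=\mu(U)>0$.

By continuity from above, every point of $U$ has degree at least $\alpha_0/4$ in $\mathcal H$. Now take $\alpha=Bu^\eta\le\alpha_0$. ∎

Give the projective plane $\mathbb P^2$ the metric $\rho(\ell,\ell')=\sin\angle(\ell,\ell')$. There is an absolute constant $C_0$ such that every closed ball of radius $2r$ is covered by $C_0$ closed balls of radius $r/2$.

**Lemma 8.** *Let $m$ be a probability measure on $\mathbb P^2$ without point masses, and let $0<\delta<1/C_0$. Then there is a closed ball $B(\ell,r)$ with $0<r<1/2$ such that*

$$
m(B(\ell,r))\ge\delta,\qquad m(B(\ell,2r))\le C_0\delta .
$$

*Proof.* Let $r_0$ be the infimum of the radii of balls of mass at least $\delta$. By compactness $r_0>0$. Choose such a ball with radius $r<2r_0$. Every ball of radius $r/2$ has mass less than $\delta$, so $m(B(\ell,2r))\le C_0\delta<1$. This also forces $2r<1$. ∎

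*Proof of Proposition 6.* Fix $\delta=\delta(\eta)\in(0,1/C_0)$ so small that $(8C_0\delta)^{1+\eta}\le\delta/8$. Put $\beta=t^{1-\eta}$.

**Step 1: separating two normals.** Apply Lemma 7 to get $U_1,u_1,\alpha_1$. Apply Lemma 8 to the distribution of the line $\mathbb R\nu(a)$ for $a\in U_1$. This distribution has no point masses, by (3). Let $X\subset X^*\subset U_1$ be the preimages of the two balls.

By (6), the pairs of $\mathcal G$ in $X\times U_1$ have measure at least $\delta u_1\alpha_1/4$. Those in $X^*\times X^*$ have measure at most $\delta u_1\alpha_1/8$. Hence

$$
\mu^2\big(\mathcal G\cap(X\times(U_1\setminus X^*))\big)\ge\frac{\delta u_1\alpha_1}8\ge\frac{\delta\beta}8u_1^{1+\eta}.
$$

Rotate the centre of the balls to the vertical axis, and write the smaller radius as $\sin\theta_0$. A line outside the larger ball makes an angle $\theta$ with the axis for which $\tan\theta\ge2\tan\theta_0$. Let $T_1$ be the rotation followed by $\operatorname{diag}(1,1,\tan\theta_0)$, scaled to have determinant one.

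After applying $T_1$, the lines coming from $X$ make an angle at most $\pi/4$ with the axis. Those coming from $U_1\setminus X^*$ make an angle at least $\arctan2$. Put $\omega_a=T_1\nu(a)/|T_1\nu(a)|$. Since $\sin(\arctan 2-\pi/4)>1/4$, the graph

$$
\mathcal G'=\{(a,b)\in\mathcal G\cap U_1^2:\ |\omega_a\times\omega_b|\ge1/4\}
$$

has measure at least $(\delta\beta/8)u_1^{1+\eta}$.

Apply Lemma 7 to $\mathcal G'$ to get $U,u,\alpha$ and $\mathcal H$. Then $\alpha\gtrsim t^{1-\eta}u^\eta\gtrsim t^{1-\eta}\alpha^\eta$, so

$$
u\gtrsim\alpha\gtrsim t. \tag{7}
$$

**Step 2: separating a third normal.** For $(a,b)\in\mathcal H$ let $\ell(a,b)=\mathbb R(\omega_a\times\omega_b)$. This line is symmetric in $a$ and $b$. Its distribution has no point masses, because $\ell(a,b)=\ell_0$ forces $T_1\nu(a)\perp\ell_0$.

Apply Lemma 8 to this distribution. After composing $T_1$ with a rotation, we may assume that the ball obtained is $B(\mathbb Re_3,r)$. Let $\mathcal H_1\subset\mathcal H_2\subset\mathcal H$ be the preimages of this ball and its double. Then

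$$
\mu^2(\mathcal H_1)\ge\delta u\alpha/4,\qquad\mu^2(\mathcal H_2)\le C_0\delta u\alpha .
$$

The set $W=\{a:\deg_{\mathcal H_2}(a)>\alpha/8\}$ has measure at most $8C_0\delta u$. So (6) gives $\mu^2(\mathcal H\cap W^2)\le\delta u\alpha/8$. Since $\mathcal H_1$ is symmetric, the set

$$
\mathcal R_0=\{(a,b)\in\mathcal H_1:a\notin W\}
$$

has measure at least $\delta u\alpha/16$. For each $(a,b)\in\mathcal R_0$, the points $c$ with $(a,c)\in\mathcal H\setminus\mathcal H_2$ have measure at least $\alpha/8$.

Take such a triple $(a,b,c)$ and put $s=\rho(\ell(a,c),\mathbb Re_3)>2r$. Then $\rho(\ell(a,b),\ell(a,c))\ge s/2$. The identity

$$
(\omega_a\times\omega_b)\times(\omega_a\times\omega_c)=\det(\omega_a,\omega_b,\omega_c)\,\omega_a
$$

therefore gives $|\det(\omega_a,\omega_b,\omega_c)|\ge s/32$.

A unit vector orthogonal to a line $\ell$ has third coordinate at most $\rho(\ell,\mathbb Re_3)$ in modulus. So, with $\Lambda=\operatorname{diag}(1,1,1/r)$,

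$$
|\Lambda\omega_a|,\ |\Lambda\omega_b|\le\sqrt2,\qquad|\Lambda\omega_c|\le2s/r .
$$

Let $T=r^{1/3}\Lambda T_1\in SL_3(\mathbb R)$. This matrix does not depend on the triple, and

$$
\Delta_T(a,b,c)=\frac{|\det(\omega_a,\omega_b,\omega_c)|/r}{|\Lambda\omega_a|\,|\Lambda\omega_b|\,|\Lambda\omega_c|}\ge\frac1{128}. \tag{8}
$$

**Step 3: the size of the conormals.** Let $Z=S_T\big((\delta\alpha/(64N))^{1/3}\big)$. By (A), $\mu(Z)\le\delta\alpha/64$. Outside $Z$ we have $|T\nu|\gtrsim\alpha^{1/3}$.

Let $\mathcal R$ consist of the pairs in $\mathcal R_0$ with neither point in $Z$. Then

$$
\mu^2(\mathcal R)\ge\delta u\alpha/32\gtrsim\alpha^2 .
$$

For each pair in $\mathcal R$, the points $c$ from Step 2 that lie outside $Z$ have measure at least $\alpha/16$. Put $\lambda(a,b)=\max(|T\nu(a)|,|T\nu(b)|)$. By (8), all these triples satisfy $J_T(a,b,c)\gtrsim\alpha^{2/3}\lambda(a,b)$.

Both $a-b$ and $a-c$ lie in $E$. So (4), with all signs positive and $h=1_{E\times E}$, gives

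$$
\alpha^{5/3}\int_{\mathcal R}\lambda\,d\mu^2\lesssim|E|^2 .
$$

The mean of $\lambda$ over $\mathcal R$ is thus $\lesssim|E|^2\alpha^{-11/3}$. Since $\lambda\gtrsim\alpha^{1/3}$ on $\mathcal R$, we obtain $|E|\gtrsim\alpha^2$. Also, $\lambda$ is at most twice its mean on at least half of $\mathcal R$. Both conclusions now follow from (7). ∎

## 4. Few pieces contribute to a given set

We make no attempt to optimize exponents.

**Proposition 9.** *There is $L_0=L_0(N)$ such that the following holds for $L\ge L_0$. Let $E=-E$ and $|E|=1$. Let $\mathcal G_1,\dots,\mathcal G_M$ be pairwise disjoint graphs with differences in $E$. Suppose that, for some $T_j\in SL_3(\mathbb R)$,*

$$
\mathcal G_j\subset S_{T_j}(L)^2,\qquad\mu^2(\mathcal G_j)\ge1/L .
$$

*Then $M\le L^{42000}$.*

*Proof.* Write $V_j=S_{T_j}(L)$, so that $\mu(V_j)\le NL^3\le L^4$. Choose even versions of the densities $G_{\mathcal G_j}$, and put

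$$
E_j=\{z\in E:G_{\mathcal G_j}(z)\ge1/(2L)\}.
$$

**Step 1: each $E_j$ is large.** Since $|E|=1$, the pairs of $\mathcal G_j$ with difference in $E_j$ form a graph of measure at least $1/(2L)$. Proposition 6, with $\eta=1/2$, $v=L^4$ and $t=L^{-14}/4$, gives $|E_j|\gtrsim L^{-28}$. Thus, for large $L$,

$$
|E_j|\ge L^{-30}. \tag{9}
$$

**Step 2: different shapes give almost disjoint sets.** Let $R=L^{6900}$. We claim that

$$
\|T_jT_k^{-1}\|\ge R\quad\Longrightarrow\quad|E_j\cap E_k|\le\tfrac12L^{-60}. \tag{10}
$$

Let $s_1\ge s_2\ge s_3$ be the singular values of $T_jT_k^{-1}$. Their product is $1$, so $s_1/s_3\ge R$. Hence $s_1/s_2$ or $s_2/s_3$ is at least $R^{1/2}$. Exchanging $j$ and $k$ exchanges these two ratios, so we may assume

$$
s_1/s_2\ge R^{1/2},\qquad\text{and hence}\qquad s_1\ge R^{1/3}=L^{2300}.
$$

Composing $T_j$ and $T_k$ on the left with rotations does not change $V_j$ or $V_k$. So we may also assume $T_j=\operatorname{diag}(s_1,s_2,s_3)T_k$. Write

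$$
p(x)=T_j\nu(x),\qquad q(x)=T_k\nu(x),\qquad \tau=L^{-70}.
$$

Define the exceptional sets of pairs

$$
\begin{aligned}
\mathcal B&=\{(a,b)\in V_j^2:\ |p_2(a)p_3(b)-p_3(a)p_2(b)|\le\tau^2\},\\
\mathcal B'&=\{(a,b)\in V_k^2:\ |q_1(a)|\le\tau\}.
\end{aligned}
$$

If $(a,b)\in\mathcal B$, then either $|p_2(a)|\le\tau$, or $|\omega\cdot p(b)|\le\tau$ for a unit vector $\omega$ depending only on $a$. By (3), both $\mathcal B$ and $\mathcal B'$ have measure $\lesssim L^5\tau$.

Consequently, the set where $G_{\mathcal B}$ or $G_{\mathcal B'}$ exceeds $1/(4L)$ has measure $\lesssim L^6\tau=L^{-64}$. Let $E'$ be the part of $E_j\cap E_k$ outside this set. It remains to bound $|E'|$.

Partition $V_j$ into the preimages under $p$ of the cubes of a grid with diameter $\tau^2/(4L)$. There are $\lesssim(L^2/\tau^2)^3=L^{426}$ nonempty cells. Call a pair of cells $(X,Y)$ *good* if $X\times Y\not\subset\mathcal B$. There are $\lesssim L^{852}$ good pairs. For each of them,

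$$
|p_2(a)p_3(b)-p_3(a)p_2(b)|\ge\tau^2/2\qquad\text{for all }(a,b)\in X\times Y .
$$

Let $X'=\{c\in V_k:|q_1(c)|>\tau\}$. Almost everywhere on $E'$ we have

$$
\sum_{(X,Y)\text{ good}}G_{X\times Y}\ge\frac1{4L},\qquad G_{X'\times V_k}\ge\frac1{4L}. \tag{11}
$$

Let $(X,Y)$ be good and let $(a,b,c)\in X\times Y\times X'$. Then

$$
|p_1(c)|\ge s_1\tau,\qquad |(p_2(c),p_3(c))|\le s_2L,\qquad |p(c)|\le s_1L .
$$

Therefore

$$
|\det(\nu(a),\nu(b),\nu(c))|=|(p(a)\times p(b))\cdot p(c)|\ge\tfrac12s_1\tau^3-s_2L^3\ge\tfrac14s_1\tau^3 ,
$$

and so $J_{T_j}(a,b,c)\ge s_1\tau^6/(16L^3)=s_1L^{-423}/16$. By (5),

$$
\int G_{X\times Y}^2\,G_{X'\times V_k}\lesssim s_1^{-1}L^{432}.
$$

Now use (11) and apply the Cauchy–Schwarz inequality to the sum over good pairs. This gives

$$
|E'|\lesssim L^3\,(L^{852})^2\,s_1^{-1}L^{432}=s_1^{-1}L^{2139}\le L^{-161}.
$$

Thus $|E_j\cap E_k|\lesssim L^{-64}$, which proves (10) for large $L$.

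**Step 3: counting.** Fix $j$. If $\|T_jT_k^{-1}\|<R$, then $\mathcal G_k\subset S_{T_j}(RL)^2$. The graphs are disjoint and each has measure at least $1/L$. By (A), there are at most $L\cdot N^2(RL)^6\le R^6L^8$ such indices $k$.

By (9), (10) and the Cauchy–Schwarz inequality on $E$,

$$
M^2L^{-60}\le\Big(\sum_j|E_j|\Big)^2\le\sum_{j,k}|E_j\cap E_k|\le MR^6L^8+\tfrac12M^2L^{-60}.
$$

Hence $M\le2R^6L^{68}\le L^{42000}$. ∎

## 5. Autocorrelations beyond $L^2$

Fix $\gamma=10^{-6}$.

**Proposition 10.** *If $A\subset S$ and $E=-E\subset\mathbb R^3$ have finite measure, then*

$$
\mu^2\{(a,b)\in A^2:a-b\in E\}\lesssim\mu(A)^{1-\gamma}|E|^{(1+\gamma)/2}. \tag{12}
$$

*Proof.* If $|E|=0$, the left side vanishes by absolute continuity.

Dilating $\mathbb R^3$ by $\lambda$ multiplies $\mu$ by $\lambda^{3/2}$ and $\nu$ by $\lambda^{1/2}$. This preserves (A) and (B) with the same $N$, and multiplies both sides of (12) by $\lambda^3$. So we may assume $|E|=1$.

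Let $\mathcal G$ be the graph in (12), and put $v=\mu(A)$. Since $\mu^2(\mathcal G)\le v^2$, we may assume that $v$ exceeds a large constant depending on $N$. Put $L=v^{15\gamma}$ and $t=v^{-4\gamma}$.

Suppose that a graph $\mathcal G'\subset\mathcal G$ has measure at least $v^{1-\gamma}$. Since $v^{1-\gamma}\ge t^{1-\gamma}v^{1+\gamma}$, Proposition 6 applies with $\eta=\gamma$. It gives a radius $\lesssim v^{44\gamma/3}$ and a subgraph of measure $\gtrsim v^{-8\gamma}$. Because $v$ is large, there is therefore $T\in SL_3(\mathbb R)$ with

$$
1/L\le\mu^2\big(\mathcal G'\cap S_T(L)^2\big)\le L^8 .
$$

The upper bound here comes from (A).

Starting from $\mathcal G$, remove such subgraphs one after another, as long as the remaining graph has measure at least $v^{1-\gamma}$. The removed graphs are disjoint. By Proposition 9, the process stops after at most $L^{42000}$ steps. Hence

$$
\mu^2(\mathcal G)\le v^{1-\gamma}+L^{42008}\le v^{1-\gamma}+v^{2/3}\le2v^{1-\gamma}.\qquad∎
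$$

Write $G_A=\mu_A*\tilde\mu_A$. This is an even function with integral $\mu(A)^2$. Applying (12) and Chebyshev's inequality to $E=\{G_A>\lambda\}$ gives

$$
|\{G_A>\lambda\}|\lesssim\mu(A)^2\min\big(\lambda^{-1},\lambda^{-2/(1-\gamma)}\big).
$$

Integrating in $\lambda$, we obtain

$$
\|G_A\|_r\lesssim_r\mu(A)^{2/r}\qquad\text{for }1<r<\frac2{1-\gamma}. \tag{13}
$$

## 6. From autocorrelations to strong type

The case $r=2$ of (13) gives only a restricted-type extension estimate. Having exponents on both sides of $2$ shows that sets of different measure interact weakly, and this gives strong type.

**Lemma 11.** *Let $\mu$ be a $\sigma$-finite Borel measure on $\mathbb R^d$. Let $1<q<\infty$, $2<r<\infty$ and $\theta>0$. Suppose that, for every set $A$ of finite measure, $G_A=\mu_A*\tilde\mu_A$ is a function satisfying*

$$
\|G_A\|_{r'}\le K\mu(A)^{2/q+2\theta},\qquad\|G_A\|_r\le K\mu(A)^{2/q-2\theta}.
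$$

*Then $\|\widehat{f\mu}\|_4\le C\|f\|_{L^{q,4}(\mu)}$, where $C$ depends only on $K,q,\theta$ and $d$.*

*Proof.* We have $G_A\in L^2$ and $\widehat{G_A}=|\widehat{\mu_A}|^2$. Let $|g|\le1_A$ and $|h|\le1_B$. Then $|g\mu*h\mu|\le\mu_A*\mu_B$. Plancherel's theorem and Hölder's inequality give

$$
\|\widehat{g\mu}\,\widehat{h\mu}\|_2^2\le\|\widehat{\mu_A}\,\widehat{\mu_B}\|_2^2=c_d\int G_AG_B\lesssim\mu(A)^{2/q+2\theta}\mu(B)^{2/q-2\theta}. \tag{14}
$$

By density it suffices to treat a simple function $f$ supported on a set of finite measure. Let $f^*$ be its decreasing rearrangement. For $j\in\mathbb Z$ put

$$
A_j=\{f^*(2^{j+1})<|f|\le f^*(2^j)\},\qquad b_j=2^{j/q}f^*(2^j),\qquad F_j=\widehat{f1_{A_j}\mu}.
$$

Then $\mu(A_j)\le2^{j+1}$, the sum $\widehat{f\mu}=\sum_jF_j$ is finite, and $\sum_jb_j^4\sim\|f\|_{L^{q,4}}^4$. By (14),

$$
\|F_jF_k\|_2\lesssim2^{-\theta(k-j)}b_jb_k\qquad(j\le k).
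$$

Therefore

$$
\begin{aligned}
\|\widehat{f\mu}\|_4^4&\le24\sum_{j_1\le j_2\le j_3\le j_4}\|F_{j_1}F_{j_4}\|_2\,\|F_{j_2}F_{j_3}\|_2\\
&\lesssim\sum_{j_1\le j_2\le j_3\le j_4}2^{-\theta(j_4-j_1)}\big(b_{j_1}^4+b_{j_2}^4+b_{j_3}^4+b_{j_4}^4\big)\lesssim\sum_jb_j^4 .
\end{aligned}
$$

The last step holds because a given index occurs in $O((l+1)^3)$ quadruples with $j_4-j_1=l$. ∎

*Proof of Theorem 1.* By (13), Lemma 11 applies with $q=2$, $r=2+\gamma$ and $\theta=1/2-1/r$. This gives (2) with a constant depending only on $N$. Lemma 4 gives the stated dependence of $N$ on the surface. ∎

*Proof of Theorem 3.* In the proof of the main theorem of [O3] (see also Comment (c) there), Oberlin shows that this measure satisfies

$$
\|G_A\|_{L^{d,\infty}}\le C_{d,D}\,\mu(A)^{(d-1)/d}.
$$

Interpolating with $\|G_A\|_1=\mu(A)^2$ gives

$$
\|G_A\|_r\lesssim\mu(A)^{2-\frac{d+1}{d-1}\left(1-\frac1r\right)}\qquad(1<r<d).
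$$

So Lemma 11 applies with

$$
r=\frac52,\qquad q=\frac{4(d-1)}{3d-5},\qquad\theta=\frac{d+1}{20(d-1)} .
$$

Since $q\le4$, we have $L^q\subset L^{q,4}$. Since $q'=4(d-1)/(d+1)$, duality finishes the proof. ∎
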